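# Small subvarieties of abelian varieties: equidistribution as currents and an optimal Bogomolov bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Autissier and Baker–Ih proved that the Galois-averaged volume measures of a generic sequence of small subvarieties of an abelian variety converge to Haar measure. We prove a sharp inequality for every subvariety of positive dimension. It needs no genericity, controls individual conjugates, and applies to the full current of integration. Its constant depends only on the dimension g of the abelian variety. We deduce that a subvariety Y of codimension c ≥ 1 in its smallest coset X has Néron–Tate height at least (5g)⁻¹⁸(deg X/deg Y)^{1/c}. This is the dependence on the degree conjectured by David and Philippon.

## 1. Introduction

Let $A$ be an abelian variety of dimension $g$ over a number field $K$, and let $L$ be a symmetric ample line bundle with canonical adelic metric $\bar L$. Let $Y\subset A$ be a geometrically integral subvariety of dimension $p\ge1$. Put
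$$D=\deg_LY,\qquad h=\hat h_L(Y)=\frac{\bar L^{p+1}\cdot Y}{(p+1)D}.$$
Arithmetic intersection numbers are always divided by $[K:\mathbb Q]$. Let $B$ be the abelian subvariety generated by $Y-Y$. Then $X=Y+B$ is the smallest coset containing $Y$.

For an embedding $\sigma:K\to\mathbb C$, the curvature $\omega$ of $\bar L$ defines a flat metric on $A_\sigma(\mathbb C)$, and hence on $X_\sigma(\mathbb C)$. In orthonormal coordinates, $\omega=\frac i2\sum dz_j\wedge d\bar z_j$. Let $\nu_\sigma=D^{-1}\omega^p\wedge[Y_\sigma]$, and let $\mu_\sigma$ be the invariant probability measure on $X_\sigma$. We write $\mathbb E$ for the mean over all $\sigma$.

### Previous results

*Equidistribution.* Extending Szpiro–Ullmo–Zhang [SUZ], Autissier [Au, Théorème 4.1] proved the following. If $(Y_n)$ is generic in a fixed $A$ and $\hat h_L(Y_n)\to0$, then the Galois averages of the measures $\nu$ converge to Haar measure. Baker and Ih [BI] proved this for *strict* sequences, those with no subsequence in a proper torsion coset. Yuan [Yu] and Chen–Moriwaki [CM] treat more general metrics and fields. These theorems give no rate.

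For points, Yap [Ya] obtains an error $O(\hat h_L(x)/\varepsilon+\varepsilon)$ for a smooth test function, provided $x$ avoids a hypersurface of degree $O(\varepsilon^{-8})$. The constants depend on $A$.

*Lower bounds for heights.* Ullmo [Ul] and Zhang [Z2] proved that $h>0$ if $Y\ne X$. The main quantitative results for general abelian varieties are these.

- David and Philippon [DP1] proved $h\gg_A D^{-2(g+1)^2}$ for principal polarizations.
- Suppose $X=A$, and let $\operatorname{ob}(Y)$ be the least degree of a hypersurface containing $Y$. Galateau [Ga] proved $h\gg_{A,L}\operatorname{ob}(Y)^{-1}(\log 3D)^{-O_g(1)}$, assuming that $A$ has a positive density of ordinary primes. Less is needed in small codimension. Checcoli, Veneziano and Viada [CVV] deduced a version relative to $X$, with an $\varepsilon$ loss in the exponents.
- For $X=A$ and $Y$ with finite stabilizer, Gao, Ge and Kühne [GGK] proved $h\ge\varepsilon(g,D)\max(1,h_{\rm Fal}(A))$, with $\varepsilon(g,D)>0$ not explicit. See also [LLY].

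The dependence on degrees predicted by David and Philippon is $h\gg\operatorname{ob}(Y)^{-1}$ when $X=A$, and $h\gg(\deg X/\deg Y)^{1/\operatorname{codim}_XY}$ in general; see [DP2], [CVV] and [Vi, §8].

### New results

Define
$$\Delta_\sigma=\sup\Big\{\Big|\int f\,d(\nu_\sigma-\mu_\sigma)\Big| \ :\ f:X_\sigma\to\mathbb R,\ \ \|f\|_\infty\operatorname{Lip}(f)\le1\Big\}.$$
For a $(p,p)$-form $\beta$ on $X_\sigma$, let $\beta^{\rm inv}$ be its average under translation by $B_\sigma$. We measure forms by the Euclidean norm of their coefficients in orthonormal coordinates, and define
$$\Delta'_\sigma=\sup\Big\{\frac1D\Big|\int_{Y_\sigma}(\beta-\beta^{\rm inv})\Big|\ :\ \|\beta\|_\infty\operatorname{Lip}(\beta)\le1\Big\}.$$

**Theorem A.** *For all $K,A,L,Y$ as above,*
$$\mathbb E\,\Delta_\sigma^4\le(4g)^{16}\,h\qquad\text{and}\qquad \mathbb E\,\Delta_\sigma'^{\,4}\le C(g)\,h .$$

Thus, if $h$ is small, most individual conjugates of $Y$ are close to invariant currents on their cosets.

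Under the hypotheses of Autissier or of Baker–Ih, their conclusion extends from measures to currents.

**Corollary B.** *Fix $(A,L)$ over a number field $K_0\subset\bar{\mathbb Q}\subset\mathbb C$. Let $(Y_n)$ be a strict (for instance generic) sequence of $p$-dimensional subvarieties of $A_{\bar{\mathbb Q}}$ with $\hat h_L(Y_n)\to0$. Let $T_n$ be the mean of the currents $[Y']/\deg_LY'$ over the $K_0$-conjugates $Y'$ of $Y_n$. Let $T_n^{\rm inv}$ be the invariant form on $A(\mathbb C)$ cohomologous to $T_n$. Then $T_n-T_n^{\rm inv}\to0$ weakly.*

Autissier's statement is this one wedged with $\omega^p$.

**Theorem C.** *Let $Z\subset X$ be a Zariski closed subset of pure codimension $c\ge1$ that contains $Y$. Then*
$$\hat h_L(Y)\ \ge\ (5g)^{-18}\Big(\frac{\deg_LX}{\deg_LZ}\Big)^{1/c}.$$

The essential minimum of $Y$ is at least $\hat h_L(Y)$ by [Z1], so it satisfies the same bound. Taking $Z=Y$, or $Z$ a hypersurface, gives both predicted inequalities. There is no logarithmic loss, no hypothesis on primes, and no dependence on $A$, $L$ or $K$ in the constant. Unlike [GGK], we obtain no factor growing with $h_{\rm Fal}(A)$, and we do not count small points.

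For fixed $A$ we also obtain a rate in the quadratic Wasserstein distance $W_2$.

**Theorem D.** *Fix $(A,L)$. There is a constant $C$, independent of $Y$ and of its field of definition, such that for all $Y\neq A$ with $X=A$,*
$$\mathbb E\,W_2(\nu_\sigma,\mu_\sigma)^2\le C\,h\log(2+1/h).$$

### Sharpness

Fix $Y\ne A$ with $X=A$, and let $Y_n$ be a component of $[n]^{-1}Y$. Then $Y_n$ lies in no proper coset, and
$$\hat h_L(Y_n)=h/n^2,\qquad \deg_LY_n\le n^{2(g-p)}D.$$
The map $[n]$ is $n$-Lipschitz, preserves $\mu$, and sends the measure $\nu$ of $Y_n$ to that of $Y$. Hence for $Y_n$ the quantities $\Delta_\sigma^4$ and $W_2^2$ are at least $n^{-2}$ times their positive values for $Y$. Also $\Delta'_\sigma\gg_g\Delta_\sigma$, by taking $\beta=f\omega^p$.

So Theorems A and C are optimal up to the constants, and Theorem D is optimal up to the logarithm.

### Method

We apply the arithmetic Hodge index theorem on $Y\times Y$, with two Poincaré classes. This shows that when $h$ is small, the tangent space $T_yY$ is nearly uncorrelated with the position $y$. Stokes' theorem then says that $\nu$ is nearly stationary for a heat flow on $X$, so it is close to $\mu$.

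Comparing the measures of different polarizations goes back to [Z1], [Ul] and [Z2]. The Hodge index theorem on powers of a curve was used by Wilms [Wi], following Zhang's work on Gross–Schoen cycles. Theorems A, C and D use neither an earlier equidistribution theorem nor the Bogomolov conjecture.

## 2. Arithmetic tools

The statements of Theorems A, C and D are unchanged when $K$ is enlarged. We therefore assume that $K$ is totally imaginary and that all the objects we use are defined over $K$.

A *class* on an abelian variety is an element $N$ of $\mathrm{NS}\otimes\mathbb R$. A rational class is represented by a symmetric rigidified $\mathbb Q$-line bundle, which has a canonical adelic metric [Z1]. Extending linearly gives a map $N\mapsto\bar N$ that commutes with pull-back by homomorphisms. The curvature $\omega_N$ of $\bar N$ at $\sigma$ is invariant. We write $N\le N'$ if $N'-N$ is nef, or equivalently if $\omega_{N'}-\omega_N\ge0$.

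We use three facts. The first two are standard; see [BGS] and [Z1].

**(F1)** Arithmetic intersection numbers of nef classes on an effective cycle are nonnegative. They are therefore monotone in each nef class.

**(F2)** On a product $V_1\times V_2$, take $\dim V_1+\dim V_2+1$ classes, each pulled back from one factor. Their arithmetic intersection number vanishes unless some factor $V_i$ supplies exactly $\dim V_i+1$ of them. In that case it is the arithmetic intersection number on $V_i$ times the geometric one on the other factor.

**(F3)** (Faltings, Hriljac, Moriwaki; adelic form by Yuan–Zhang [YZ, Theorem 1.3].) Consider a normal, geometrically connected projective variety of dimension $n\ge1$ over $K$. Let $\bar N_1,\dots,\bar N_{n-1}$ be nef adelic line bundles with each $N_i$ big. Let $\bar M$ be an integrable adelic line bundle with $M\cdot N_1\cdots N_{n-1}=0$. Then $\bar M^2\cdot\bar N_1\cdots\bar N_{n-1}\le0$.

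Let $W$ be a geometrically integral subvariety of dimension $n\geq 1$ of an abelian variety, and let $N_1,\dots,N_{n-1}$ be nef classes. Let $\Omega$ be a positive multiple of $N_1\cdots N_{n-1}\cdot W$. We write $\bar\Omega$ and $\omega_\Omega$ for the corresponding arithmetic product and positive current.

**Lemma 1.** *Suppose that $H_0\cdot\Omega>0$ for an ample line bundle $H_0$, and let $M$ be a class with $M\cdot\Omega=0$. There are numbers $\theta_\sigma\ge0$ with $\mathbb E\,\theta_\sigma\le-\bar M^2\bar\Omega$ such that*
$$\Big(\int\phi\;\omega_M\wedge\omega_\Omega\Big)^2\le\theta_\sigma\int\frac i\pi\,\partial\phi\wedge\bar\partial\phi\wedge\omega_\Omega$$
*for every smooth real function $\phi$ on a fixed resolution of $W_\sigma$. Moreover, if $H\pm M$ are both nef, then $-\bar M^2\bar\Omega\le\bar H^2\bar\Omega$.*

*Proof.* Work on a resolution of $W$ over $K$, and call the two integrals $I_\sigma(\phi)$ and $Q_\sigma(\phi)$. Let $(\phi_\sigma)$ be a family of smooth functions compatible with complex conjugation. Multiplying the archimedean metrics of $\bar M$ by $e^{-\phi_\sigma}$ and applying (F3) gives
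$$\bar M^2\bar\Omega+\mathbb E\big(2I_\sigma(\phi_\sigma)-Q_\sigma(\phi_\sigma)\big)\le0,\tag{1}$$
provided $M$ is rational and the $N_i$ are rational and ample.

In general, approximate the $N_i$ by rational ample classes and $M$ by rational classes. Restore orthogonality by subtracting from $M$ a multiple of $H_0$, which tends to zero. Each term of (1) is polynomial in the classes, so (1) holds in the limit.

Put $\theta_\sigma=\sup_\phi(2I_\sigma(\phi)-Q_\sigma(\phi))\ge0$. We have $\theta_{\bar\sigma}=\theta_\sigma$, and $\phi_\sigma$ can be chosen freely at one embedding of each conjugate pair. So (1) gives the bound on $\mathbb E\,\theta_\sigma$. Replacing $\phi$ by $t\phi$ and optimizing in $t$ gives $I_\sigma^2\le\theta_\sigma Q_\sigma$.

For the last claim, add the two inequalities $(\bar H\pm\bar M)^2\bar\Omega\ge0$. ∎

For classes $N,N'$ on $A$, put
$$d(N)=\frac{N\cdot L^{p-1}\cdot Y}{D},\qquad q(N,N')=\frac{\bar N\cdot\bar N'\cdot\bar L^{p-1}\cdot Y}{D},\qquad \eta=q(L,L)=(p+1)h.$$
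Lemma 1 on $Y$ with $M=N-d(N)L$ gives $q(M,M)\le0$, and hence $q(N,N)\le2d(N)q(N,L)$. By (F1),
$$0\le N\le tL\quad\Longrightarrow\quad q(N,N)\le2t\,d(N)\,\eta.\tag{2}$$

On $A\times A$, let $N_1,N_2,N^+,N^-$ be the pull-backs of $N$ by the maps $x,\ y,\ x+y,\ x-y$. Put $\tilde N=N_1+N_2$. Then
$$N^\pm=\tilde N\pm P_N,$$
where $P_N$ is the Poincaré class of $N$. If $N$ is nef, then $0\le N^\pm\le2\tilde N$.

## 3. Tangent spaces are nearly uncorrelated with position

Fix $\sigma$, which we often omit from the notation. Let $V=\operatorname{Lie}A_\sigma(\mathbb C)$, with the Hermitian form given by $\omega$. Classes on $A$ correspond to Rosati-symmetric elements of $\operatorname{End}(A)\otimes\mathbb R$ [BL, §5.2]. Such an element acts on $V$ as the Hermitian operator that represents $\omega_N$ with respect to $\omega$. We denote this operator by $N$ too.

For a smooth point $y\in Y_\sigma$, let $\Pi_y$ be the orthogonal projection of $V$ onto $T_yY$. For a class $N$ and a $(1,0)$-form $\alpha$, we have on the smooth locus of $Y$
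$$\omega_N\wedge\omega^{p-1}=\tfrac1p\operatorname{tr}(N\Pi)\,\omega^p,\qquad \tfrac i2\alpha\wedge\bar\alpha\wedge\omega^{p-1}=\tfrac1p|\alpha\circ\Pi|^2\,\omega^p.\tag{3}$$
Put $S=\int\Pi\,d\nu$. Then $0\le S\le1$ and $d(N)=\operatorname{tr}(NS)/p$. The next lemma identifies $S$ with a multiple of the classical Morikawa–Matsusaka endomorphism.

**Lemma 2.** *The operator $S$ is induced by a Rosati-symmetric element $s\in\operatorname{End}(A)\otimes\mathbb Q$ that does not depend on $\sigma$. Its image is $\operatorname{Lie}B$.*

*Proof.* Cut $Y$ by $p-1$ general members of $|3L|$, and let $\mathcal C$ be the normalization of the resulting integral curve. Let $u:\operatorname{Jac}\mathcal C\to A$ be the induced homomorphism. Let $u^\dagger$ be its adjoint for the principal polarization and $L$.

The Riemann form of the Jacobian is dual to the form $\frac i2\int_{\mathcal C}\alpha\wedge\bar\alpha$ on holomorphic differentials. For $v\in V$ and $\alpha=\langle\cdot,v\rangle$, formula (3) therefore gives
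$$\langle uu^\dagger v,v\rangle=\frac i2\int_{\mathcal C}\alpha\wedge\bar\alpha=3^{p-1}\int_Y\frac i2\alpha\wedge\bar\alpha\wedge\omega^{p-1}=\frac{3^{p-1}D}{p}\langle Sv,v\rangle .$$
So we may take $s=p\,3^{1-p}D^{-1}uu^\dagger$.

The image of $S$ is the span of the spaces $T_yY$, so it lies in $\operatorname{Lie}B$. It is also the Lie algebra of the abelian subvariety $B'=\operatorname{im}s$. The map $Y\to A/B'$ has zero differential and is therefore constant. Hence $B\subset B'$. ∎

The characteristic polynomial of $s$ is the square of that of $S$, so the eigenvalues of $S$ do not depend on $\sigma$. The spectral projection $E_\lambda$ for an eigenvalue $\lambda$ is a real polynomial in $s$. It is therefore a class on $A$, independent of $\sigma$, and
$$0\le E_\lambda\le L,\qquad d(E_\lambda)=\lambda\operatorname{rank}(E_\lambda)/p .$$

For a smooth real function $\psi$ on $X_\sigma$, put
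$$R(\psi)=\int\psi\,(\Pi-S)\,d\nu,\qquad \mathcal E(\psi)=\int|\partial\psi\circ\Pi|^2\,d\nu .$$
Operators are measured in the Hilbert–Schmidt norm.

**Proposition 3.** *There are numbers $\epsilon_\sigma\ge0$ with $\mathbb E\,\epsilon_\sigma\le904\,g^6h$ such that, for all eigenvalues $0<\lambda\le\kappa$ of $S$ and all $\psi$,*
$$\|E_\lambda R(\psi)E_\kappa\|^4\le\epsilon_\sigma\,\lambda\kappa^2\,\|\psi\|_\infty^2\,\mathcal E(\psi).$$

The eigenvalues can be arbitrarily small. The factor $\lambda\kappa^2$ is what makes the final constants uniform.

*Proof.* Put $N=E_\lambda$, $N'=E_\kappa$, $a=g\lambda/p$ and $b=g\kappa/p$. Put $c=\lambda/p$ if $\lambda=\kappa$, and $c=0$ otherwise. We apply Lemma 1 on $Y\times Y$ with
$$M=P_N+c\tilde L,\qquad \Omega=N'^+\cdot\Theta,\qquad\text{where }\ \Theta=D^{-2}L_1^{p-1}L_2^{p-1}\cdot(Y\times Y).$$

*Step 1: the measure $\omega_M\wedge\omega_\Omega$.* Take orthonormal bases $(e_j)$ of $T_xY$ and $(f_k)$ of $T_yY$, with coordinates $u_j$ and $w_k$. On $T_xY\oplus T_yY$,
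$$\omega_{P_N}=\frac i2\sum_{j,k}\big(\langle Ne_j,f_k\rangle\,du_j\wedge d\bar w_k+\langle f_k,Ne_j\rangle\,dw_k\wedge d\bar u_j\big).$$
In the expansion of $\omega_M\wedge\omega_\Omega$, terms with exactly one Poincaré factor vanish by bidegree. For the term with two such factors, use
$$du_j\wedge d\bar w_k\wedge dw_k\wedge d\bar u_j=-\,du_j\wedge d\bar u_j\wedge dw_k\wedge d\bar w_k$$
and $\sum_{j,k}\langle Ne_j,f_k\rangle\langle f_k,N'e_j\rangle=\operatorname{tr}(N\Pi_xN'\Pi_y)$. Together with (3), this gives
$$\omega_M\wedge\omega_\Omega=\Big[-\frac2{p^2}\operatorname{Re}\operatorname{tr}(N\Pi_xN'\Pi_y)+\frac cp\operatorname{tr}\big(N'(\Pi_x+\Pi_y)\big)\Big]d\nu(x)\,d\nu(y).\tag{4}$$
The total mass is $-\frac2{p^2}\operatorname{tr}(NSN'S)+\frac{2c}p\operatorname{tr}(N'S)$, which is zero by the choice of $c$. Also $\tilde L\cdot\Omega=2d(N')>0$. So Lemma 1 applies and provides numbers $\theta_\sigma$.

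*Step 2: the arithmetic term.* Let $F=N+cL$. The classes $\tilde F+M=N^++2c\tilde L$ and $\tilde F-M=N^-$ are nef, and $N'^+\le2\tilde N'$. Lemma 1, (F1) and (F2) give
$$\mathbb E\,\theta_\sigma\le2(\bar F_1+\bar F_2)^2(\bar N'_1+\bar N'_2)\bar\Theta=4\,q(F,F)\,d(N')+8\,q(F,N')\,d(F).$$
We have $F\le2L$, $F+N'\le3L$, $d(F)\le2a$, $d(N')\le b$ and $a\le b$. So (2) gives
$$q(F,F)\le8a\eta,\qquad 2q(F,N')\le q(F+N',F+N')\le18b\eta.$$
Therefore
$$\mathbb E\,\theta_\sigma\le176\,ab\,\eta.\tag{5}$$

*Step 3: the test function.* Suppose first that $\int\psi\,d\nu=0$, so that $R=R(\psi)=\int\psi\,\Pi\,d\nu$. This operator is Hermitian. Take $\phi(x,y)=\psi(x)\psi(y)$. The second term of (4) integrates to zero against $\phi$, so
$$\int\phi\;\omega_M\wedge\omega_\Omega=-\frac2{p^2}\operatorname{tr}(NRN'R)=-\frac2{p^2}\|E_\lambda RE_\kappa\|^2.$$
By $N'^+\le2\tilde N'$ and (3),
$$\int\frac i\pi\partial\phi\wedge\bar\partial\phi\wedge\omega_\Omega\le4\cdot\frac{2}{\pi p}\,\mathcal E(\psi)\int\psi^2\,\frac{\operatorname{tr}(N'\Pi)}p\,d\nu\le\frac{8b}{\pi p}\|\psi\|_\infty^2\,\mathcal E(\psi).$$
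Lemma 1 now gives
$$\|E_\lambda RE_\kappa\|^4\le u_\sigma^{\lambda\kappa}\,\lambda\kappa^2\|\psi\|_\infty^2\mathcal E(\psi),\qquad u_\sigma^{\lambda\kappa}=\frac{2p^3b\,\theta_\sigma}{\pi\lambda\kappa^2}.$$
By (5) and $\eta\le2gh$, we have $\mathbb E\,u_\sigma^{\lambda\kappa}\le\frac{352}\pi g^3\eta\le226\,g^4h$.

For general $\psi$, subtract $\int\psi\,d\nu$. This changes neither $R(\psi)$ nor $\mathcal E(\psi)$, and at most doubles $\|\psi\|_\infty$. So we may take $\epsilon_\sigma=4\sum_{\lambda\le\kappa}u_\sigma^{\lambda\kappa}$, a sum of at most $g^2$ terms. ∎

## 4. Heat flow: the first inequality of Theorem A

Let $g'=\dim X$. Choose an orthonormal basis $e_1,\dots,e_{g'}$ of $\operatorname{Lie}B$ with $Se_j=\lambda_je_j$, and let $z_j$ be the coordinates. By Lemma 2, every $\lambda_j$ is positive. For a function $u$ on $X_\sigma$, define
$$G_tu(x)=\pi^{-g'}\int_{\mathbb C^{g'}}u\Big(x+\sum_j\sqrt{t\lambda_j}\,\zeta_je_j\Big)e^{-|\zeta|^2}d\zeta .$$
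This is the semigroup generated by $\sum_j\lambda_j\partial_j\bar\partial_j$. It commutes with derivatives and does not increase sup norms. Integration by parts gives
$$\|\partial_jG_tu\|_\infty,\ \|\bar\partial_jG_tu\|_\infty\le(t\lambda_j)^{-1/2}\|u\|_\infty.\tag{6}$$

Let $f$ be a real Lipschitz function, and put $m=\|f\|_\infty$ and $\ell=\operatorname{Lip}f$. By convolution we may assume that $f$ is smooth. As $t\to\infty$, $G_tf$ tends uniformly to $\int f\,d\mu$.

Put $\psi_{jk}=\partial_j\bar\partial_kG_tf$. Stokes' theorem on a resolution of $Y$ gives $\int_Y\partial\bar\partial G_tf\wedge\omega^{p-1}=0$. In terms of the matrix entries of $\Pi$, this says $\sum_{j,k}\int\psi_{jk}\Pi_{jk}\,d\nu=0$. Hence
$$\frac d{dt}\int G_tf\,d\nu=\sum_{j,k}\int\psi_{jk}S_{jk}\,d\nu=-\sum_{j,k}\int\psi_{jk}(\Pi_{jk}-S_{jk})\,d\nu.\tag{7}$$

Fix $j,k$, and write $\{\lambda_j,\lambda_k\}=\{\lambda,\kappa\}$ with $\lambda\le\kappa$. We have $\psi_{jk}=G_{t/3}w$, where $w=(\partial_jG_{t/3})(\bar\partial_kG_{t/3})f$. We can either apply (6) twice, or let the derivative belonging to $\lambda$ fall on $f$ and apply (6) once. This gives
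$$\|w\|_\infty\le U:=\min\Big(\frac{3m}{t\sqrt{\lambda\kappa}},\ \frac{\ell}{\sqrt{t\kappa}}\Big).$$

Let $\psi$ be the real or imaginary part of $\psi_{jk}$. Then $\|\psi\|_\infty\le U$, and by (6) we have $|\partial_i\psi|^2\le3U^2/(t\lambda_i)$ for each $i$. Since $\int|dz_i\circ\Pi|^2d\nu=\lambda_i$, the Cauchy–Schwarz inequality gives
$$\mathcal E(\psi)\le g\sum_i\frac{3U^2}{t\lambda_i}\,\lambda_i\le\frac{3g^2U^2}t .$$

As $R(\psi)$ is Hermitian, its $(j,k)$ entry is at most $\|E_\lambda R(\psi)E_\kappa\|$ in absolute value. Proposition 3 therefore bounds the $(j,k)$ term on the right of (7) by
$$2U\Big(\frac{3g^2\epsilon_\sigma\lambda\kappa^2}t\Big)^{1/4}=2(3g^2\epsilon_\sigma)^{1/4}\,\lambda\min\big(3m(\lambda t)^{-5/4},\ \ell(\lambda t)^{-3/4}\big).$$
When we integrate over $t$, the substitution $\tau=\lambda t$ removes the eigenvalue, and
$$\int_0^\infty\min(3m\tau^{-5/4},\ell\tau^{-3/4})\,d\tau=8\sqrt{3m\ell}.$$
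Summing over the at most $g^2$ pairs $(j,k)$, we get
$$\Big|\int f\,d(\nu-\mu)\Big|\le16\sqrt3\,g^2(3g^2\epsilon_\sigma)^{1/4}\sqrt{m\ell}.$$
Thus $\Delta_\sigma^4\le27\cdot2^{16}g^{10}\epsilon_\sigma$. Since $27\cdot904<2^{16}$, we conclude that $\mathbb E\,\Delta_\sigma^4\le(4g)^{16}h$. ∎

## 5. Currents

In this section, implied constants depend only on $g$. Put $\Gamma=\int\Lambda^p\Pi\,d\nu\in\operatorname{End}(\Lambda^pV)$. Each $\Lambda^p\Pi_y$ is a projection of rank one, so $\|\Gamma\|\le1$.

**Proposition 4.** *There are numbers $\epsilon'_\sigma\ge0$ with $\mathbb E\,\epsilon'_\sigma\ll h$ such that, for every smooth real $\psi$ on $X_\sigma$,*
$$\Big\|\int\psi\,(\Lambda^p\Pi-\Gamma)\,d\nu\Big\|^4\le\epsilon'_\sigma\|\psi\|_\infty^2\operatorname{Lip}(\psi)^2.$$

*Proof.* As before, we may assume $\int\psi\,d\nu=0$, and we put $\phi(x,y)=\psi(x)\psi(y)$. Let $H=\tilde L$ and $H'=2H+P_L$, so that $H\le H'\le3H$. For $0\le k\le2p$, define
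$$J_k=D^{-2}\int_{Y\times Y}\phi\;\omega_{H'}^k\wedge\omega_H^{2p-k}.$$
Then $J_0=0$.

For $k<2p$, let $\Omega_k=D^{-2}H'^kH^{2p-1-k}\cdot(Y\times Y)$. Choose $c_k\in[1,3]$ so that $M_k=H'-c_kH$ satisfies $M_k\cdot\Omega_k=0$. The classes $2H\pm M_k$ are nef. By (F1) and (F2), the numbers $\theta_{k,\sigma}$ given by Lemma 1 satisfy
$$\mathbb E\,\theta_{k,\sigma}\le4\bar H^2\bar\Omega_k\le8\cdot3^k\binom{2p+1}p\eta\ll h.$$
Since $\omega_{H'}\le3\omega_H$, the same lemma gives
$$|J_{k+1}-c_kJ_k|\ll\theta_{k,\sigma}^{1/2}\|\psi\|_\infty\operatorname{Lip}\psi.$$
By induction, every $J_k$ is $\ll(\sum_i\theta_{i,\sigma})^{1/2}\|\psi\|_\infty\operatorname{Lip}\psi$. Since $P_L=H'-2H$, the same bound holds for $D^{-2}\int\phi\,\omega_{P_L}^{2p}$.

In orthonormal bases of $T_xY$ and $T_yY$, the form $\omega_{P_L}$ has matrix $\left(\begin{smallmatrix}0&G\\G^*&0\end{smallmatrix}\right)$, where $G$ is the matrix of inner products between the two bases. Its determinant is
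$$(-1)^p|\det G|^2=(-1)^p\operatorname{tr}(\Lambda^p\Pi_x\,\Lambda^p\Pi_y).$$
Therefore
$$D^{-2}\int_{Y\times Y}\phi\;\omega_{P_L}^{2p}=(-1)^p\binom{2p}p\Big\|\int\psi\,\Lambda^p\Pi\,d\nu\Big\|^2,$$
and the proposition follows. ∎

**End of the proof of Theorem A.** Identify a $(p,p)$-form $\beta$ on $X_\sigma$ with the function to $\operatorname{End}(\Lambda^p\operatorname{Lie}B)$ characterized as follows: on every $p$-plane, with orthogonal projection $\Pi$, the form restricts to $\operatorname{tr}(\beta\,\Lambda^p\Pi)\,\omega^p$. Up to constants depending on $p$, the matrix entries of this function are the coefficients of $\beta$. Then
$$\frac1D\int_Y\beta=\int\operatorname{tr}\big(\beta(\Lambda^p\Pi-\Gamma)\big)d\nu+\int\operatorname{tr}(\beta\Gamma)\,d\nu,\qquad \frac1D\int_Y\beta^{\rm inv}=\int\operatorname{tr}(\beta\Gamma)\,d\mu.\tag{8}$$
We may assume that $\beta$ is smooth. Apply Proposition 4 and the definition of $\Delta_\sigma$ to the real and imaginary parts of its entries. This gives $\Delta_\sigma'^{\,4}\ll\epsilon'_\sigma+\Delta_\sigma^4$, whose mean is $\ll h$. ∎

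**Proof of Corollary B.** The group of $p$-cycles on $A_{\bar{\mathbb Q}}$ modulo homological equivalence is finitely generated. The Galois group preserves homological equivalence, by comparison with étale cohomology. So there is a finite Galois extension $K_1/K_0$ over which it acts trivially on this group.

Each $T_n$ is the mean of the analogous currents over $K_1$ for the varieties $\tau Y_n$, where $\tau$ runs over fixed lifts of the elements of $\operatorname{Gal}(K_1/K_0)$. Each sequence $(\tau Y_n)$ is strict and has heights tending to zero. We may therefore assume $K_1=K_0$.

All conjugates of $Y_n$ now have the same cohomology class. They have the same operator $\Gamma=\Gamma_n$, because $\Gamma$ is determined by integrals of invariant forms.

Let $\beta$ be a smooth $(p,p)$-form on $A(\mathbb C)$, viewed as a function to $\operatorname{End}(\Lambda^pV)$, and let $\bar\nu_n=T_n\wedge\omega^p$. The embeddings that extend the inclusion of $K_0$ form a fixed proportion $1/[K_0:\mathbb Q]$ of all embeddings. So Proposition 4 and the first identity in (8) give
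$$T_n(\beta)=\int\operatorname{tr}(\beta\Gamma_n)\,d\bar\nu_n+o(1).$$
By [BI, Theorem 1.1], or by [Au, Théorème 4.1] in the generic case, $\bar\nu_n$ tends to the Haar probability measure $\mu_A$. The operators $\Gamma_n$ are bounded, so
$$T_n(\beta)=\int\operatorname{tr}(\beta\Gamma_n)\,d\mu_A+o(1)=T_n^{\rm inv}(\beta)+o(1).\qquad∎$$

## 6. Proof of Theorem C

We show that a thin neighbourhood of $Z$ has Haar measure less than $1/2$, although it carries all of $\nu$. Put
$$n=\dim Z=g'-c,\qquad \delta=\frac{\deg_LZ}{\deg_LX},\qquad r^2=\frac{\delta^{-1/c}}{50g^2}.$$
Fix $\sigma$, and let $\tilde Z$ be the preimage of $Z_\sigma$ in the universal cover $\mathbb C^{g'}$ of $X_\sigma$. For $x\in X_\sigma$, let $v(x)$ be the $2n$-dimensional volume of the part of $\tilde Z$ within distance $(n+1)r$ of a fixed lift of $x$.

The volumes of $Z_\sigma$ and $X_\sigma$ are $\deg_LZ/n!$ and $\deg_LX/g'!$. So Fubini's theorem gives
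$$\int v\,d\mu=\frac{\delta\,\pi^{g'}((n+1)r)^{2g'}}{n!}.$$
If $\operatorname{dist}(x,Z_\sigma)\le r$, the ball defining $v(x)$ contains a ball of radius $nr$ centred on $\tilde Z$. Lelong's lower bound for the volume of an analytic set then gives $v(x)\ge\pi^n(nr)^{2n}/n!$. Since $n+1\le g$, Markov's inequality yields
$$\mu\{x:\operatorname{dist}(x,Z_\sigma)\le r\}\le\Big(1+\frac1n\Big)^{2n}\delta\,(\pi g^2r^2)^c\le e^2\Big(\frac\pi{50}\Big)^c<\frac12 .$$

The function $f=\sqrt r\,\min(1,\operatorname{dist}(\cdot,Z_\sigma)/r)$ satisfies $\|f\|_\infty\operatorname{Lip}f\le1$. It vanishes on $Y_\sigma$, and $\int f\,d\mu\ge\sqrt r/2$. Thus $\Delta_\sigma^4\ge r^2/16$ for every $\sigma$. By Theorem A,
$$h\ge\frac{\delta^{-1/c}}{800\,g^2(4g)^{16}}\ge(5g)^{-18}\,\delta^{-1/c},$$
because $800\cdot4^{16}<5^{18}$. ∎

## 7. Proof of Theorem D

We use an interpolation determinant, in the spirit of the bases of Baker and Looper used in [Ya]. The passage from decay of the Bergman kernel to a transport bound is inspired by [LO]. Here $C$ denotes various constants that depend only on $(A,L)$.

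Put $c_g=(5g)^{-18}$. We have $h>0$ by Theorem C. Since $W_2$ is bounded, we may assume $h<c_g$. Choose a square $m=n^2$ with $c_g/(4h)\le m<c_g/h$, and put $k=h^0(L^m)=m^gh^0(L)$. The zero set of a nonzero section of $L^m$ has degree at most $m\deg_LA$. By Theorem C, it cannot contain $Y$.

*Step 1: a basis of bounded norm.* Fix a nonzero section $s_0$ of $L$, with sup norm $a_v$ at each place $v$. The section $[n]^*s_0$ of $L^m$ has the same sup norms.

The theta group of $L^m$ acts irreducibly on $H^0(A_{\bar K},L^m)$ [Mu, §1]. Each of its elements is a scalar times an element of finite order. Each element also scales the canonical metric by a constant at every place. Indeed, translation by a $j$-torsion point preserves $[j]^*\bar L\simeq\bar L^{j^2}$. So the elements of finite order are isometries.

After enlarging $K$, we therefore have a basis $s_1,\dots,s_k$ of $H^0(L^m)$ whose members all have sup norms $a_v$. The section
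$$\Phi(x_1,\dots,x_k)=\det(s_i(x_j))$$
does not vanish identically on $Y^k$, because the restrictions $s_i|_Y$ are linearly independent. At a finite place, $\|\Phi\|_v\le a_v^k$.

*Step 2: the archimedean places.* Write $A_\sigma(\mathbb C)=V/\Lambda$. Let $(t_i)$ be an orthonormal basis of $H^0(L^m)$ for $L^2(\mu)$, and let $\Psi=\det(t_i(x_j))$. Hadamard's inequality gives $\|\Phi\|\le a_\sigma^k\|\Psi\|$.

The Bergman kernel $\mathcal K(x,y)=\sum t_i(x)\otimes\overline{t_i(y)}$ is the $\Lambda$-periodization of the Fock kernel. With our normalizations, the Fock kernel has norm $k\,e^{-\pi m|x-y|^2/2}$. Therefore
$$\|\mathcal K(x,y)\|\le Ck\,e^{-\pi m\operatorname{dist}(x,y)^2/2},\qquad \Big|\frac{\|\mathcal K(y,y)\|}k-1\Big|\le\sum_{0\ne\gamma\in\Lambda}e^{-\pi m|\gamma|^2/2}\le\frac Cm .$$
In particular, the probability measure $\mu'=k^{-1}\|\mathcal K(y,y)\|\,\mu$ satisfies $W_2(\mu',\mu)^2\le C/m$.

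For $\mathbf x\in A_\sigma^k$, put $\delta_{\mathbf x}=\frac1k\sum\delta_{x_j}$. Expanding the determinant over permutations gives
$$\|\Psi(\mathbf x)\|\,\|\Psi(\mathbf y)\|=\|\det\mathcal K(x_i,y_j)\|\le(Ck^2)^k\exp\Big(-\frac{\pi mk}2W_2(\delta_{\mathbf x},\delta_{\mathbf y})^2\Big).$$
Take logarithms, and integrate $\mathbf x$ against $\nu^{\otimes k}$ and $\mathbf y$ against $\rho=\|\Psi\|^2\mu^{\otimes k}/k!$. By orthonormality, $\rho$ is a probability measure whose marginals all equal $\mu'$. By Jensen's inequality, $\int\log\|\Psi\|\,d\rho\ge\frac12\log k!\ge0$. Since $W_2^2$ is jointly convex, we obtain
$$\frac1k\int\log\|\Phi\|\,d\nu^{\otimes k}\le\log a_\sigma+\log(Ck^2)-\frac{\pi m}2W_2(\nu,\mu')^2.\tag{9}$$

*Step 3: summing over places.* Let $\bar L_j$ be the pull-back of $\bar L$ from the $j$-th factor of $A^k$. By (F2),
$$D^{-k}\Big(m\sum_j\bar L_j\Big)\cdot\bar L_1^p\cdots\bar L_k^p\cdot Y^k=mk\eta .$$
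By the induction formula for heights [CT], the left side equals
$$D^{-k}\,\bar L_1^p\cdots\bar L_k^p\cdot\operatorname{div}(\Phi|_{Y^k})-\sum_v\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]}\int\log\|\Phi\|_v\,d\pi_v .$$
Here each $\pi_v$ is a probability measure, equal to $\nu_\sigma^{\otimes k}$ at an archimedean place. The first term is nonnegative by (F1). The weighted sum of the $\log a_v$ is a constant independent of $K$. So Step 1 and (9) give
$$\frac{\pi m}2\,\mathbb E\,W_2(\nu_\sigma,\mu'_\sigma)^2\le m\eta+C\log(2m).$$
The triangle inequality now gives $\mathbb E\,W_2(\nu_\sigma,\mu_\sigma)^2\le C\big(h+\log(2m)/m\big)$. The choice of $m$ completes the proof. ∎
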